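\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Optimal scattering bounds for 3d NLS]{Optimal scattering bounds for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal growth, in terms of the size of the data, of the Sobolev norm and of critical spacetime norms for the defocusing cubic Schr\"odinger equation in $H^s(\R^3)$, $\frac34<s\le1$. For solutions of mass $M$ and energy $E$ we also find the best constant in $\|u\|_{L^8_tL^4_x}^8\le C(ME)^{7/6}$. The proofs rest on a Morawetz inequality whose weight is an optimal transport potential for $|u(t)|^2$. It is saturated by large data, whereas the interaction Morawetz inequality gives the exponent $\frac32$ in place of $\frac76$.
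\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0\in H^s(\R^3).
\end{equation}
For $s>\frac12$ it is locally well-posed \cite{CW}. The mass and, when $s\ge1$, the energy,
\[
M=\int_{\R^3}|u|^2\,dx,\qquad
E(u)=\int_{\R^3}\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx,
\]
are constant in time. A global solution \emph{scatters} if the limits $u^\pm=\lim_{t\to\pm\infty}e^{-it\Delta}u(t)$ exist in $H^s$.

Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved global well-posedness and scattering for $s>\frac45$. They did so by bounding $\sup_t\|u(t)\|_{H^s}$ and a global spacetime norm of $u$ by a function of $\|u_0\|_{H^s}$. Su and Zhao \cite{SZ} have since reached every $s>\frac12$. Our aim is to determine the best possible form of such bounds.

The equation is invariant under $u\mapsto\lambda u(\lambda^2t,\lambda x)$, so we measure size by the scale-invariant quantity
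\[
[f]_s=\|f\|_{L^2}^{1-\frac1{2s}}\|f\|_{\dot H^s}^{\frac1{2s}}\le\|f\|_{H^s}.
\]
The scale-invariant spacetime norms are $L^q_tL^r_x$ with $\frac2q+\frac3r=1$. The following is our main theorem.

\begin{theorem}\label{main}
Let $\frac34<s\le1$ and $\Lambda\ge1$. If $u_0\in H^s(\R^3)$ and $[u_0]_s\le\Lambda$, then the global solution of \eqref{nls} and its asymptotic states satisfy
\begin{align}
\sup_{t\in\R}\,[u(t)]_s+[u^\pm]_s&\lesssim\Lambda^{3/2},\label{sob}\\
\|u\|_{L^q_tL^r_x(\R\times\R^3)}&\lesssim\Lambda^{1-\frac1q}
\qquad\Big(\frac2q+\frac3r=1,\quad 6\le q\le\infty\Big),\label{crit}\\
\|u\|_{L^5_{t,x}(\R\times\R^3)}&\lesssim\Lambda.\label{five}
\end{align}
The bounds \eqref{sob} and \eqref{crit} are optimal. If $f\neq0$ is any real Schwartz function and $u_0=\Lambda f$, then for all $\Lambda\ge1$,
\begin{equation}\label{lower}
[u^\pm]_s\gtrsim_f\Lambda^{3/2},\qquad \|u\|_{L^q_tL^r_x}\gtrsim_f\Lambda^{1-\frac1q}.
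\end{equation}
For $\frac12<s\le\frac34$, the bounds \eqref{sob}--\eqref{five} hold with $\Lambda^\gamma$ in place of $\Lambda$ on the right, for any $\gamma>\frac{2s}{6s-3}$.
\end{theorem}

The optimal range contains the whole range of \cite{CKSTT}, and at $s=\frac34$ the exponents are optimal up to an arbitrarily small loss. Since $[f]_1\le[f]_s$ for $s>1$, the spacetime bounds also hold for smoother data. For finite energy solutions we can identify the constant as well. Set
\[
c_*=\frac2{\sqrt{21}}\Big(\frac{15}{14\pi}\Big)^{1/3},\qquad
C_*=2^{17/6}c_*\int_0^1(1-z^2)^{2/3}\,dz\approx1.606 .
\]

\begin{theorem}\label{best}
Every $H^1$ solution of \eqref{nls} satisfies, for all $t_1<t_2$,
\begin{equation}\label{bestmor}
\int_{t_1}^{t_2}\|u(t)\|_{L^4}^{16/3}\,dt\le c_*M^{7/6}\big(\|\nabla u(t_1)\|_{L^2}+\|\nabla u(t_2)\|_{L^2}\big),
\end{equation}
and
\begin{equation}\label{bestcrit}
\|u\|_{L^8_tL^4_x(\R\times\R^3)}^8\le C_*(ME)^{7/6}.
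\end{equation}
Neither $c_*$ nor $C_*$ can be replaced by a smaller number.
\end{theorem}

The constants are approached by large data for which $|u_0|^2$ is close to a multiple of $(1-|x|^2)_+$. This is the profile of the self-similar Thomas--Fermi solution familiar from the physics of condensates \cite{CD}.

We now place these results among earlier ones. Energy space scattering is due to Ginibre and Velo \cite{GV}. Below the energy space, Bourgain \cite{B} obtained global solutions for $s>\frac{11}{13}$. After \cite{CKSTT}, the scattering threshold was lowered to $\frac57$ by Dodson \cite{D1}, to $\frac{49}{74}$ by Su \cite{Su}, and to $\frac12$ by Dodson \cite{D2} for radial data and by Su and Zhao \cite{SZ} in general. In the critical space $\dot H^{1/2}$, scattering is known for solutions that remain bounded \cite{KM} and for radial data \cite{CSSWZ}. Polynomial bounds for radial data in a critical Besov space appear in \cite{D3}.

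The spacetime input in \cite{CKSTT,D1,Su,SZ} is the interaction Morawetz inequality
\[
\|u\|_{L^4_{t,x}}^4\lesssim M\sup_t\|u(t)\|_{\dot H^{1/2}}^2 .
\]
With energy conservation it gives $\|u\|_{L^8_tL^4_x}^8\lesssim(ME)^{3/2}$. We replace it by
\begin{equation}\label{newmor}
\int\!\!\int|u|^{14/3}\,dx\,dt\lesssim M^{1/3}\sup_t\,[u(t)]_s^2,\qquad \tfrac12<s\le1,
\end{equation}
in which both sides have size $\Lambda^{11/3}$ for the data $\Lambda f$. Existence and scattering for the solutions in Theorem \ref{main} are already contained in \cite{SZ}, and for $s<1$ we use the almost conservation law of that paper. The contribution here is \eqref{newmor}, the optimal exponents, and the best constants.

The idea of taking a multiplier from Brenier's theorem is due to Serre \cite{Serre}. For compressible gases he bounds $\iint\rho^{1/3}p$ in terms of mass and energy, and \eqref{newmor} is the formal analogue with $\rho=|u|^2$ and pressure $p=\rho^2$. His theorem requires a positive semidefinite stress tensor, which the Schr\"odinger equation does not have because of the quantum pressure. We show that the quantum pressure nevertheless contributes with the good sign when the weight transports $|u|^2$ to a log-concave measure. The tools for this are Caffarelli's maximum principle \cite{Ca2} and the twice differentiated Monge--Amp\`ere equation, as used by Kolesnikov \cite{Ko}. The way we retain sharp constants follows \cite{Mc,CNV}. In one dimension, with a uniform target measure, our action reduces to the interaction Morawetz action of \cite{PV}.

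We do not determine the optimal exponents for $\frac12<s<\frac34$, nor for the $L^5_{t,x}$ norm, where the exponent lies between $\frac45$ and $1$. Scattering for general data in $\dot H^{1/2}$ is also left open.

Section 2 constructs the transport action and proves \eqref{newmor} and \eqref{bestmor}. Section 3 recalls the almost conservation law and adapts the local theory to the $L^{14/3}_{t,x}$ norm. Section 4 combines these by scaling, and then proves the lower bounds and completes the proof of Theorem \ref{best}.

We close the introduction with notation and the linear estimates. Implicit constants may depend on $s$ and $\gamma$. We write $\|\cdot\|_p$ for the $L^p(\R^3)$ norm, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $A:B=\tr(AB)$ for symmetric matrices. Repeated indices are summed. Schwartz data give global solutions which are smooth in $t$ with values in the Schwartz class (see \cite{Caz}); we call these \emph{Schwartz solutions}. A pair $(q,r)$ is \emph{admissible} if $q,r\ge2$ and $\frac2q+\frac3r=\frac32$. For such pairs the Strichartz estimates \cite{KT} give
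\begin{equation}\label{str}
\|w\|_{L^q_tL^r_x([t_0,t_1]\times\R^3)}\lesssim\|w(t_0)\|_2+\|(i\partial_t+\Delta)w\|_{L^{10/7}_{t,x}([t_0,t_1]\times\R^3)}.
\end{equation}

\section{The transport action and a spacetime $L^{14/3}$ estimate}

Throughout this section $u$ is a nonzero Schwartz solution.

\subsection{Morawetz actions with convex weights}

The local conservation laws for mass and momentum are
\begin{equation}\label{laws}
\partial_t|u|^2+\nabla\cdot j=0,\qquad \partial_tj+\nabla\cdot T=0,
\end{equation}
where
\[
j=2\operatorname{Im}(\bar u\nabla u),\qquad
T=4\operatorname{Re}(\nabla u\otimes\nabla\bar u)-D^2|u|^2+|u|^4\,\Id .
\]
The Morawetz action with weight $\psi$ is $\int j\cdot\nabla\psi\,dx$. Lin and Strauss \cite{LS} take $\psi=|x|$, and \cite{CKSTT} takes $\psi=|x|*|u|^2$. Convexity alone suffices to bound such an action below the energy regularity.

\begin{lemma}\label{action}
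Let $\frac12<s\le1$, and let $\psi$ be smooth and convex with $|\nabla\psi|\le1$. Then for Schwartz $f$,
\[
\Big|\int\bar f\,\nabla f\cdot\nabla\psi\,dx\Big|\lesssim[f]_s^2 .
\]
\end{lemma}

\begin{proof}
It suffices to treat the term containing $\partial_1$. Fix $x'=(x_2,x_3)$ and put $g=f(\cdot,x')$ and $b=\partial_1\psi(\cdot,x')$. Then $b$ is nondecreasing and $|b|\le1$, so $\|b'\|_{L^1(\R)}\le2$. Let $g=\sum g_N$ be the homogeneous Littlewood--Paley decomposition on the line. We claim that
\[
\Big|\int b\,\bar g_K\,g_N'\,dx_1\Big|\lesssim(KN)^{1/2}\|g_K\|_{L^2}\|g_N\|_{L^2}.
\]
For $N\le K$ this is Cauchy--Schwarz. For $N>K$, integration by parts bounds the left side by $\|g_K'\|_{L^2}\|g_N\|_{L^2}+2\|g_K\|_{L^\infty}\|g_N\|_{L^\infty}$, and Bernstein's inequality applies. Since $s>\frac12$,
\[
\Big|\int b\,\bar g\,g'\,dx_1\Big|\lesssim\Big(\sum_NN^{1/2}\|g_N\|_{L^2}\Big)^2\lesssim\|g\|_{L^2(\R)}^{2-\frac1s}\|g\|_{\dot H^s(\R)}^{\frac1s}.
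\]
Now integrate in $x'$ and use H\"older's inequality.
\end{proof}

\subsection{The transport action}

Let $\mathbb B$ be the open unit ball in $\R^3$. We use the following theorem of Brenier \cite{Br} and Caffarelli \cite{Ca1}; for regularity with an unbounded source domain see \cite{ADM,CF}.

\begin{theorem}\label{brenier}
Let $\rho$ be smooth and positive on $\R^3$ with $\int\langle x\rangle^2\rho<\infty$. Let $\nu$ be smooth and positive on $\overline{\mathbb B}$ with $\int_{\mathbb B}\nu=\int\rho$. There is a smooth convex function $\psi$, unique up to a constant, such that $\nabla\psi$ is a diffeomorphism from $\R^3$ onto $\mathbb B$ and
\begin{equation}\label{MA}
\nu(\nabla\psi)\det D^2\psi=\rho .
\end{equation}
Among all maps $Y$ pushing $\rho\,dx$ forward to $\nu\,dy$, the map $\nabla\psi$ maximizes $\int x\cdot Y(x)\rho(x)\,dx$.
\end{theorem}

Because $u$ may vanish, we add a small stationary background. Fix $0<\epsilon\le1$ and $1<\theta\le2$, and define
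\[
\beta(x)=\epsilon\langle x\rangle^{-3},\qquad \rho(t,x)=|u(t,x)|^2+\beta(x)^2,\qquad M_\epsilon=\int\rho\,dx .
\]
Let $\sigma$ be the probability density on $\mathbb B$ proportional to $\theta-|y|^2$, and put $\nu=M_\epsilon\sigma$. Two properties of these choices will matter. First, $W=-\log\nu$ satisfies $D^2W\ge\Id$ on $\mathbb B$. Second, $D^2\log\rho(t)$ is bounded for each $t$, because $u(t)$ is Schwartz.

Let $\psi_t$ be given by Theorem \ref{brenier} for $\rho(t)$ and $\nu$. The \emph{transport action} is
\[
\mathcal A(t)=\int j(t,x)\cdot\nabla\psi_t(x)\,dx .
\]
Since $|j|\le2|u||\nabla u|$ and $\nabla\psi_t$ pushes $\rho(t)$ to $\nu$,
\begin{equation}\label{Abound}
|\mathcal A(t)|\le2\|\nabla u(t)\|_2\Big(M_\epsilon\int|y|^2\sigma\,dy\Big)^{1/2}.
\end{equation}

\begin{proposition}\label{mono}
For $t_1<t_2$,
\[
\mathcal A(t_2)-\mathcal A(t_1)\ge\int_{t_1}^{t_2}\big(G(t)-C\epsilon^2\big)\,dt,
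\]
where $C$ is an absolute constant and
\[
G(t)=3\max\Big\{(M_\epsilon\|\sigma\|_\infty)^{-1/3}\|u(t)\|_{14/3}^{14/3},\ (M_\epsilon\|\sigma\|_2)^{-2/3}\|u(t)\|_4^{16/3}\Big\}.
\]
\end{proposition}

Before proving the proposition we draw its consequences.

\begin{corollary}\label{mor}
The inequality \eqref{bestmor} holds. Moreover, for $\frac12<s\le1$,
\begin{equation}\label{mor143}
\int_{t_1}^{t_2}\!\!\int|u|^{14/3}\,dx\,dt\lesssim M^{1/3}\big([u(t_1)]_s^2+[u(t_2)]_s^2\big).
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{mor143}, take $\theta=2$, use the first entry of $G$ and Lemma \ref{action}, and let $\epsilon\to0$. The second entry of $G$ and \eqref{Abound} give, as $\epsilon\to0$, the inequality \eqref{bestmor} with the constant
\[
\frac23\Big(\int\sigma^2\Big)^{1/3}\Big(\int|y|^2\sigma\Big)^{1/2}.
\]
As $\theta\to1$, the density $\sigma$ tends uniformly on $\mathbb B$ to $\sigma_*=\frac{15}{8\pi}(1-|y|^2)_+$, for which
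\begin{equation}\label{moments}
\int\sigma_*=1,\qquad\int|y|^2\sigma_*=\frac37,\qquad\int\sigma_*^2=\frac{15}{14\pi}.
\end{equation}
The constant therefore tends to $c_*$.
\end{proof}

The next two lemmas concern a fixed time. We write $\psi=\psi_t$ and $H=D^2\psi$, and allow constants to depend on $\rho$ and $\nu$. The first lemma is Caffarelli's argument \cite{Ca2}, included for completeness.

\begin{lemma}\label{hess}
The matrix $H$ is bounded on $\R^3$.
\end{lemma}

\begin{proof}
Given $\eta>0$, choose finitely many points $x_k$ such that the vectors $y_k=\nabla\psi(x_k)$ are $\eta$-dense in $\overline{\mathbb B}$. Convexity gives $(\nabla\psi(x)-y_k)\cdot(x-x_k)\ge0$, and hence
\[
\nabla\psi(x)\cdot\frac x{|x|}\ge1-\eta-\frac{2\max_k|x_k|}{|x|}.
\]
As $|\nabla\psi|<1$, it follows that $\nabla\psi(x)-x/|x|\to0$ when $|x|\to\infty$.

Fix $h\in\R^3$ and write $\delta F(x)=F(x+h)+F(x-h)-2F(x)$. By convexity,
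\begin{equation}\label{second}
0\le\delta\psi(x)\le\big(\nabla\psi(x+h)-\nabla\psi(x-h)\big)\cdot h .
\end{equation}
So $\delta\psi$ tends to zero at infinity and attains its maximum at some $x_0$. At this point $\nabla\psi(x_0\pm h)=\nabla\psi(x_0)\pm z$ for some $z$, and $\delta H(x_0)\le0$. Since $\log\det$ is concave and increasing on positive matrices, $\delta(\log\det H)(x_0)\le0$. Then $D^2W\ge\Id$ and \eqref{MA} give
\[
|z|^2\le\delta\big(W(\nabla\psi)\big)(x_0)=\delta(\log\det H)(x_0)-\delta(\log\rho)(x_0)\le C|h|^2 .
\]
By \eqref{second}, $\delta\psi\le2z\cdot h\le C'|h|^2$ everywhere. Let $h\to0$.
\end{proof}

The second lemma gives the sign of the quantum pressure.

\begin{lemma}\label{quantum}
We have $\displaystyle-\int\rho\,H:D^2\log\rho\,dx\ge0$.
\end{lemma}

\begin{proof}
Denote derivatives by subscripts and the entries of $H^{-1}$ by $\psi^{ij}$. Define
\[
LF=\psi^{ij}F_{ij}-W_i(\nabla\psi)F_i .
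\]
By \eqref{MA}, $\rho H^{-1}=\nu(\nabla\psi)\cof H$. The rows of $\cof H$ are divergence free, so $\partial_i(\rho\psi^{ij})=-\rho W_j(\nabla\psi)$. Therefore
\begin{equation}\label{div}
\rho\,LF=\partial_i(\rho\,\psi^{ij}F_j).
\end{equation}
Differentiating $\log\rho=\log\det H-W(\nabla\psi)$ twice gives
\[
(\log\rho)_{ab}=L\psi_{ab}-P_{ab},\qquad
P_{ab}=\tr(H^{-1}H_aH^{-1}H_b)+W_{ij}(\nabla\psi)\psi_{ia}\psi_{jb}.
\]
The first term of $P$ is the Gram matrix of the three symmetric matrices $H^{-1/2}H_aH^{-1/2}$, and $W$ is convex. Hence $P\ge0$, and
\[
-H:D^2\log\rho\ge-\psi_{ab}L\psi_{ab}.
\]
For real $\chi\in C_c^\infty$ and real smooth $F$, the identity \eqref{div} yields
\[
-\int\chi^2\rho\,F\,LF=\int\rho\,\psi^{ij}\big((\chi F)_i(\chi F)_j-F^2\chi_i\chi_j\big)\ge-\int\rho\,F^2\psi^{ij}\chi_i\chi_j .
\]
Take $F=\psi_{ab}$ and sum over $a,b$. By Lemma \ref{hess}, the matrix $\rho H^{-1}=\nu(\nabla\psi)\cof H$ is bounded and $H:H\le C\Delta\psi$. Thus
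\begin{equation}\label{cut}
-\int\chi^2\rho\,H:D^2\log\rho\ge-C\int\Delta\psi\,|\nabla\chi|^2\ge-C\int\big|\nabla|\nabla\chi|^2\big|,
\end{equation}
where the last step integrates by parts and uses $|\nabla\psi|\le1$.

Choose $\chi=\zeta(\log|x|/\log R)$, where $\zeta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. For large $R$, the last integrand in \eqref{cut} is $O(|x|^{-3}(\log R)^{-2})$ and is supported in $R\le|x|\le R^2$. Its integral is $O(1/\log R)$. Since $H$ and $D^2\log\rho$ are bounded and $\rho$ is integrable, we may let $R\to\infty$ on the left.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
Put $v=j/\rho$ and $S=T-j\otimes j/\rho$. Both are smooth in $t$ with values in the Schwartz class. Since $\beta$ does not depend on time, \eqref{laws} becomes
\begin{equation}\label{euler}
\partial_t\rho+\nabla\cdot(\rho v)=0,\qquad\rho(\partial_tv+v\cdot\nabla v)=-\nabla\cdot S .
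\end{equation}

\emph{Step 1: a lower bound for the stress.} Let $\omega$ be a unit vector and $\partial=\omega\cdot\nabla$. From $2(\bar u\,\partial u+\beta\,\partial\beta)=\partial\rho+i\,\omega\cdot j$ and Cauchy--Schwarz,
\[
(\partial\rho)^2+(\omega\cdot j)^2\le4\rho\big(|\partial u|^2+(\partial\beta)^2\big).
\]
Consequently
\[
\omega\cdot S\omega\ge-\rho\,\partial^2\log\rho+|u|^4+\partial^2(\beta^2)-4(\partial\beta)^2 .
\]
The last two terms are $O(\epsilon^2\langle x\rangle^{-8})$ with an absolute constant. Also $H\ge0$, and $\int\langle x\rangle^{-8}\Delta\psi\le\int|\nabla\langle x\rangle^{-8}|$. Writing $J=\det H$, we deduce from Lemma \ref{quantum} and the arithmetic--geometric mean inequality that
\[
\int S:H\ge\int|u|^4\Delta\psi-C\epsilon^2\ge3\int|u|^4J^{1/3}-C\epsilon^2 .
\]
We bound the last integral in two ways. By \eqref{MA}, $J\ge|u|^2/(M_\epsilon\|\sigma\|_\infty)$, which gives the first entry of $G$. For the second entry, combine
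\[
\int|u|^4\le\Big(\int|u|^4J^{1/3}\Big)^{3/4}\Big(\int\frac{\rho^2}J\Big)^{1/4}
\]
with $\int\rho^2/J=\int\rho\,\nu(\nabla\psi)=M_\epsilon^2\|\sigma\|_2^2$. We have shown that
\begin{equation}\label{stress}
\int S(t):D^2\psi_t\,dx\ge\widetilde G(t):=G(t)-C\epsilon^2 .
\end{equation}

\emph{Step 2: the motion of the weight.} To avoid differentiating $\psi_t$ in time, we use the maximizing property in Theorem \ref{brenier}. Let
\[
\mathcal C(t)=\int x\cdot\nabla\psi_t(x)\,\rho(t,x)\,dx .
\]
Let $X$ be the flow map of $v$ from time $t$ to time $t+h$, where $h$ has either sign. By \eqref{euler}, $X$ is a diffeomorphism pushing $\rho(t)$ to $\rho(t+h)$. So $\nabla\psi_t\circ X^{-1}$ pushes $\rho(t+h)$ to $\nu$, and
\[
\mathcal C(t+h)\ge\int X(x)\cdot\nabla\psi_t(x)\,\rho(t,x)\,dx .
\]
Uniformly in $x$ and for $t,t+h\in[t_1,t_2]$,
\[
X(x)=x+hv+\tfrac12h^2(\partial_tv+v\cdot\nabla v)+O(|h|^3).
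\]
Insert this expansion, use \eqref{euler}, and integrate by parts in the second-order term. By \eqref{stress},
\[
\mathcal C(t+h)\ge\mathcal C(t)+h\mathcal A(t)+\tfrac12h^2\widetilde G(t)-O(|h|^3).
\]
Now take $h>0$ and add the same inequality with $(t,h)$ replaced by $(t+h,-h)$. Dividing by $h$ gives
\[
\mathcal A(t+h)-\mathcal A(t)\ge\tfrac12h\big(\widetilde G(t)+\widetilde G(t+h)\big)-O(h^2).
\]
Sum over a uniform partition of $[t_1,t_2]$ and let $h\to0$. Since $\widetilde G$ is continuous, the proposition follows.
\end{proof}

\section{Almost Conservation Law}

For $\frac12<s<1$ and dyadic $N\ge2$, let $I$ be the smoothing operator of \cite{CKSTT}, with the Fourier conventions of \cite{SZ}. Its symbol is $m(\xi/N)$, where $m$ is a fixed smooth, positive, radially nonincreasing function with
\[
m(\xi)=1\quad(|\xi|\le1),\qquad m(\xi)=|\xi|^{s-1}\quad(|\xi|\ge2).
\]
For $s=1$ we let $I$ be the identity. The following result is due to Su and Zhao when $s<1$, and is energy conservation when $s=1$.

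\begin{proposition}[\cite{SZ}]\label{acl}
Let $\frac12<s\le1$ and $\kappa>0$. There is $N_0(s,\kappa)$ with the following property. If $N\ge N_0$ and $u$ is a Schwartz solution with
\[
\|u_0\|_2\le N^\kappa,\qquad E(Iu_0)\le\tfrac12,
\]
then $E(Iu(t))\le1$ for all $t\in\R$.
\end{proposition}

Since \cite{SZ} needs only one value of $\kappa$, we record the estimates of that paper from which this form is read off. They are collected in \cite[\S1.4]{SZ}. Let $\mathcal J\ni0$ be a compact interval on which $E(Iu)\le1$, let $N$ be large, and put $\mu=\max(1,\|u_0\|_2)$ and $\ell=\log(\mu N)$. The best constant $B(R)\ge1$ in a bilinear estimate on $\mathcal J$ for frequencies above $R$ is nonincreasing in $R\ge1$, and satisfies
\begin{gather*}
B(R)\lesssim\mu^{12},\qquad
B(R)\le C+C\ell^3R^{-1}B(c_1R)\quad(N^{1/2}\le R\le N),\\
\int_{\mathcal J}\Big|\frac d{dt}E(Iu(t))\Big|\,dt\lesssim\ell^3N^{-1}B(c_2N),
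\end{gather*}
with constants $C$ and $0<c_1,c_2<1$ depending only on $s$. If $\mu\le N^\kappa$ and $N\ge N_0(s,\kappa)$, the coefficient in the recursion is at most $N^{-1/4}$. Iterating $k\gtrsim\log N$ times gives
\[
B(c_2N)\lesssim1+N^{12\kappa-k/4}\lesssim1 .
\]
So $E(Iu)$ varies by at most $\frac14$ on $\mathcal J$, and a continuity argument gives the proposition.

We also need a version of \cite[Lemma 3.1]{CKSTT} in which smallness is measured in $L^{14/3}_{t,x}$. Split $u=u_\lo+u_\hi$ using a smooth Fourier cutoff which equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. The Mikhlin theorem gives, uniformly in $N$,
\begin{equation}\label{mik}
\||\nabla|^au_\hi\|_r\lesssim\|\nabla Iu\|_r\qquad(0\le a\le s,\quad 2\le r\le6).
\end{equation}
Since $I$ acts as the identity on $u_\lo$, the bound $E(Iu)\le1$ implies
\begin{equation}\label{fixed}
\|\nabla u_\lo\|_2+\|u_\lo\|_4+\|u_\lo\|_\infty+\|u_\hi\|_{H^s}\lesssim1 .
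\end{equation}

\begin{lemma}\label{local}
Let $\frac12<s\le1$. There is $\eta=\eta(s)>0$ such that the following holds. If $u$ is a Schwartz solution with $E(Iu)\le1$ on $[t_0,t_1]$ and $\|u\|_{L^{14/3}_{t,x}([t_0,t_1]\times\R^3)}\le\eta$, then on this interval
\[
\|u\|_{L^5_{t,x}}+\|u_\hi\|_{L^6_tL^{9/2}_x}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Take all norms over $[t_0,t]$, and set
\[
Z(t)=\|\nabla Iu\|_{L^\infty_tL^2_x}+\|\nabla Iu\|_{L^2_tL^6_x}.
\]
This function is continuous, controls every admissible norm of $\nabla Iu$, and has $Z(t_0)\le\sqrt2$. By \eqref{str} and the product rule for $\nabla I$, whose constant is independent of $N$ (see \cite[\S3]{CKSTT} and \cite[Lemma 2.1]{SZ}),
\[
Z\lesssim1+\|u\|_{L^5_{t,x}}^2\|\nabla Iu\|_{L^{10/3}_{t,x}}\lesssim1+\|u\|_{L^5_{t,x}}^2Z .
\]
Let $p=\frac{10}{3-2s}>5$. Sobolev embedding and \eqref{mik} give $\|u_\hi\|_{L^p_{t,x}}\lesssim Z$, while $\|u_\lo\|_{L^\infty_{t,x}}\lesssim1$ by \eqref{fixed}. Interpolating each of these with the $L^{14/3}_{t,x}$ bound gives
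\[
\|u\|_{L^5_{t,x}}\lesssim\eta^c(1+Z)
\]
for some $c=c(s)>0$. Thus $Z\lesssim1+\eta^{2c}(1+Z)^3$, and for small $\eta$ continuity gives $Z(t_1)\lesssim1$. Finally, $(6,\frac{18}7)$ is admissible, so
\[
\|u_\hi\|_{L^6_tL^{9/2}_x}\lesssim\||\nabla|^{1/2}u_\hi\|_{L^6_tL^{18/7}_x}\lesssim Z(t_1). \qedhere
\]
\end{proof}

\section{Proof of Main Theorem}

The upper bounds come from the following statement about solutions of bounded modified energy and large mass.

\begin{proposition}\label{uniform}
Let $\frac12<s\le1$. Suppose $u$ is a Schwartz solution with $\|u_0\|_2=\mu\ge1$ and $E(Iu(t))\le1$ for all $t$. Then
\[
\sup_t\,[u(t)]_s\lesssim\mu^{1/2},\qquad
\|u\|_{L^5_{t,x}}\lesssim\mu^{1/3},\qquad
\|u\|_{L^q_tL^r_x}\lesssim\mu^{\frac13(1-\frac1q)}
\]
for all $(q,r)$ as in \eqref{crit}.
\end{proposition}

\begin{proof}
By \eqref{fixed} and mass conservation, $\|u(t)\|_{\dot H^s}\lesssim\mu^{1-s}+1$. Hence $[u(t)]_s^2\lesssim\mu$, and \eqref{mor143} gives
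\begin{equation}\label{count}
\int_\R\!\int|u|^{14/3}\,dx\,dt\lesssim\mu^{5/3}.
\end{equation}
Any compact time interval can therefore be cut into $O(\mu^{5/3})$ pieces on which Lemma \ref{local} applies. Summing over the pieces,
\[
\|u\|_{L^5_{t,x}}^5+\|u_\hi\|_{L^6_tL^{9/2}_x}^6\lesssim\mu^{5/3}.
\]
For the low frequencies, H\"older's inequality, \eqref{fixed} and \eqref{count} give
\[
\|u_\lo\|_{L^6_tL^{9/2}_x}^6\le\|u_\lo\|_{L^{14/3}_{t,x}}^{14/3}\|u_\lo\|_{L^\infty_tL^4_x}^{4/3}\lesssim\mu^{5/3}.
\]
This proves the last bound for $q=6$. For $q=\infty$ we have
\[
\|u(t)\|_3\lesssim\|u_\lo\|_2^{1/3}\|u_\lo\|_4^{2/3}+\|u_\hi\|_{\dot H^{1/2}}\lesssim\mu^{1/3}.
\]
The remaining values of $q$ follow by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{SZ}, solutions are global, scatter, and depend continuously on the data in $H^s$ on compact time intervals. By approximation and Fatou's lemma it is enough to treat nonzero Schwartz data. Also $[u^\pm]_s=\lim_{t\to\pm\infty}[u(t)]_s$, since the free flow preserves $[\,\cdot\,]_s$.

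\emph{Upper bounds.} Take $\gamma=1$ if $s>\frac34$, and take $\gamma$ as in the theorem otherwise. In both cases
\[
\delta=2s-1-\frac{2s}{3\gamma}>0 .
\]
Let $C_0$ be a large constant depending on $s$ and $\gamma$. Rescale the solution so that
\[
\|u_0\|_2=\mu:=C_0\Lambda^{3\gamma}.
\]
None of the quantities in the theorem changes. The hypothesis $[u_0]_s\le\Lambda$ now gives
\[
\|u_0\|_{\dot H^s}\le\Lambda^{2s}\mu^{1-2s}\le\mu^{-\delta}.
\]
Choose a dyadic $N$ with $\mu^\delta\le N<2\mu^\delta$. Then
\[
\|\nabla Iu_0\|_2\lesssim N^{1-s}\mu^{-\delta}\lesssim\mu^{-s\delta}.
\]
For the potential energy we use $\dot H^{3/4}\subset L^4$. If $s\le\frac34$, then
\[
\|Iu_0\|_4\lesssim N^{\frac34-s}\|u_0\|_{\dot H^s}\lesssim\mu^{-s\delta}.
\]
If $s>\frac34$, then interpolation gives
\[
\|Iu_0\|_4\lesssim\|u_0\|_{\dot H^{3/4}}\le\mu^{-1/2}[u_0]_s^{3/2}\le C_0^{-1/2}.
\]
For large $C_0$ we therefore have $E(Iu_0)\le\frac12$, $\mu\le N^{1/\delta}$ and $N\ge N_0(s,1/\delta)$. Proposition \ref{acl} gives $E(Iu(t))\le1$ for all $t$. Proposition \ref{uniform}, with $\mu\sim\Lambda^{3\gamma}$, now gives \eqref{sob}--\eqref{five} with $\Lambda^\gamma$ on the right.

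\emph{Lower bounds.} By \eqref{laws}, every nonzero Schwartz solution satisfies
\begin{equation}\label{variance}
\Big|\frac d{dt}\|xu(t)\|_2\Big|\le2\|\nabla u(t)\|_2 .
\end{equation}
Let $u_0=\Lambda f$, and allow constants to depend on $f$. Then $M\sim\Lambda^2$ and $E\lesssim\Lambda^4$, so \eqref{variance} gives $\|xu(t)\|_2\lesssim\Lambda$ for $|t|\le1/\Lambda$. At these times half of the mass lies in a ball whose radius depends only on $f$. By H\"older's inequality, $\|u(t)\|_r\gtrsim\Lambda$ for $r\ge2$ and $|t|\le1/\Lambda$. This proves the second bound in \eqref{lower}, for every $q$, and it also gives
\[
\int_{-1}^1\!\int|u|^{14/3}\,dx\,dt\gtrsim\Lambda^{11/3}.
\]
Since $f$ is real, $u(-t)=\overline{u(t)}$. Applying \eqref{mor143} on $[-t,t]$ with $t\ge1$, we get
\[
\Lambda^{11/3}\lesssim\Lambda^{2/3}[u(\pm t)]_s^2 .
\]
Letting $t\to\infty$ gives the first bound in \eqref{lower}.
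\end{proof}

It remains to treat the constants for finite energy solutions.

\begin{proof}[Proof of Theorem \ref{best}]
Corollary \ref{mor} gives \eqref{bestmor} for Schwartz solutions, and continuous dependence extends it to $H^1$ solutions. Assume $u\ne0$ and write
\[
V(t)=\|u(t)\|_4^4,\qquad K(t)=\|\nabla u(t)\|_2,\qquad k_1=\sqrt{2E},
\]
so that $V=4E-2K^2$ and $K\le k_1$. Applying \eqref{bestmor} with both endpoints in the set $\{t:K(t)\le k\}$ shows that
\begin{equation}\label{level}
\int_{\{K\le k\}}V^{4/3}\,dt\le2c_*M^{7/6}k .
\end{equation}
The function $\Phi(k)=(4E-2k^2)^{2/3}$ decreases on $[0,k_1]$ and vanishes at $k_1$. Since $V^2=\Phi(K)V^{4/3}$, Fubini's theorem and \eqref{level} give
\begin{align*}
\int_\R V^2\,dt&=\int_0^{k_1}(-\Phi'(k))\int_{\{K\le k\}}V^{4/3}\,dt\,dk\\
&\le2c_*M^{7/6}\int_0^{k_1}\Phi(k)\,dk=C_*(ME)^{7/6}.
\end{align*}
This is \eqref{bestcrit}.

To prove optimality we derive a matching lower bound for Schwartz solutions. Define $R(t)>0$ by $\|xu(t)\|_2^2=\frac37MR(t)^2$, and let
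\[
\rho_*(x)=MR^{-3}\sigma_*(x/R)=b\,(1-|x|^2/R^2)_+,\qquad b=\tfrac{15}{8\pi}MR^{-3}.
\]
By \eqref{moments}, $\rho_*$ and $|u|^2$ have the same integral and the same second moment. Hence
\[
\int|u|^2\rho_*\ge b\int|u|^2\Big(1-\frac{|x|^2}{R^2}\Big)=b\int\rho_*\Big(1-\frac{|x|^2}{R^2}\Big)=\int\rho_*^2 ,
\]
and Cauchy--Schwarz gives
\[
V(t)\ge V_*(t):=\int\rho_*^2=\frac{15}{14\pi}M^2R(t)^{-3}.
\]
Define $K_*(t)>0$ by $V_*=4E-2K_*^2$, so that $K_*\ge K$. By \eqref{variance}, $|R'|\le2(\frac7{3M})^{1/2}K_*$. Therefore
\[
|K_*'|=\frac{3V_*}{4K_*R}|R'|\le\frac32\Big(\frac7{3M}\Big)^{1/2}\frac{V_*}R=\frac{V_*^{4/3}}{c_*M^{7/6}} .
\]
For $p\in\{\frac43,2\}$ it follows that
\[
V^p\ge V_*^p\ge c_*M^{7/6}(4E-2K_*^2)^{p-\frac43}|K_*'| .
\]
By \eqref{level}, $V^{4/3}$ is integrable on $\R$. So $K_*$ comes arbitrarily close to $k_1$ on each of the half-lines $t>0$ and $t<0$, and
\begin{equation}\label{match}
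\int_\R V^p\,dt\ge2c_*M^{7/6}\int_{K_*(0)}^{k_1}(4E-2k^2)^{p-\frac43}\,dk .
\end{equation}

Now take $u_0=\Lambda f$ with $0\ne f\in C_c^\infty$. Then $R(0)$ does not depend on $\Lambda$, and
\[
\frac{K_*(0)^2}{k_1^2}=1-\frac{V_*(0)}{4E}\longrightarrow1-\frac{15\|f\|_2^4}{14\pi R(0)^3\|f\|_4^4}\qquad(\Lambda\to\infty).
\]
By \eqref{moments}, this limit is as small as we wish if $f$ is supported in $\mathbb B$ and is uniformly close to $\sqrt{\sigma_*}$. So there are Schwartz solutions for which $K_*(0)/k_1$ is arbitrarily small. For these, \eqref{match} with $p=2$ shows that $C_*$ is optimal. If \eqref{bestmor} held with a constant $c<c_*$, we would have $\int_\R V^{4/3}\,dt\le2cM^{7/6}k_1$, which contradicts \eqref{match} with $p=\frac43$.
\end{proof}

\end{document}
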